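\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title{The singular set for a quasiconvex\\ integral functional}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a minimizer of a smooth, autonomous, strongly quasiconvex functional in $n\ge2$ variables can have a singular set of any Hausdorff dimension $d<n$, and that $d=n$ occurs for functionals of linear growth on $\BV$. For growth of order $p>1$, with the natural bound on the second derivatives of the integrand, the dimension is always less than $n$.
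\end{abstract}

\section{Introduction}

This work determines how large the singular set can be for a minimizer $u\colon\Omega\subset\R^n\to\R^N$ of
\begin{equation}\label{eq:functional}
\mathcal F(u)=\int_\Omega F(\nabla u)\,dx+\int_\Omega F^\infty\left(\frac{dD^su}{d|D^su|}\right)d|D^su|.
\end{equation}
The integrand $F$ is strongly quasiconvex and grows like $E_p(A):=(1+|A|^2)^{p/2}$. For $p=1$ the functional is defined on $\BV$. For $p>1$ it is defined on $W^{1,p}$ and the second term is absent. Definitions are collected in Section \ref{sec:prelim}.

Quasiconvexity yields minimizers through lower semicontinuity. This was proved for $p>1$ in \cite{AF1}, for linear growth in \cite{ADM}, and for linear growth with a general reference measure by Kristensen and Lahti \cite{KL}. The regularity of these minimizers is much less well understood, even when the reference measure is the Lebesgue measure and $F$ is smooth. Evans \cite{Ev} proved that the singular set $\Sigma(u)$ has measure zero; see also \cite{AF2,CFM,DGK}, and \cite{GK,ILR} for linear growth. Kristensen and Mingione \cite{KM} obtained $\dim\Sigma(u)<n$ under the additional assumption that $u$ is Lipschitz.

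For uniformly convex $F$ with bounded Hessian one has $\dim\Sigma(u)\le n-2$, and $\Sigma(u)$ is empty if $n=2$ \cite{Gi}. Singular minimizers of such functionals exist for $n\ge3$ \cite{Ne,SY,MoS}. It has been a long-standing question whether the convex bounds survive under quasiconvexity. The nowhere $C^1$ maps of \cite{MS,Sz,KT} are critical points or weak local minimizers, but not minimizers. The planar examples of \cite{Be} do not have smooth strongly quasiconvex integrands, and one-homogeneous singularities are impossible in the plane \cite{Ph}.

We first construct a Lipschitz map that is singular on a given self-similar Cantor set and whose gradient lies in a compact set $K$ with two rigidity properties. From these properties we produce a strongly quasiconvex integrand that attains its minimum exactly on $K$. This gives our main result, proved in Section \ref{sec:below}.

\begin{theorem}\label{thm:main}
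For every $n\ge2$ there is $N=N(n)$ with the following property. Let $0\le d<n$, $1\le p<\infty$ and $\Omega=(-1,1)^n$. Then there are
\begin{itemize}
\item $F\in C^\infty(\R^{N\times n})$, equal to $E_p$ outside a compact set, such that $F-\ell E_p$ is quasiconvex for some $\ell>0$, and
\item a Lipschitz map $u\colon\Omega\to\R^N$, which is the unique minimizer of $\mathcal F$ for its boundary values,
\end{itemize}
such that $\Sigma(u)$ is a nonempty compact set of Hausdorff dimension $d$.
\end{theorem}

Thus full regularity fails in two dimensions, the bound $n-2$ fails in every dimension, and the bound of \cite{KM} cannot be replaced by any smaller number depending only on $n$, $N$ and $p$. In the other direction we remove the Lipschitz assumption from \cite{KM}. Put $V(A):=(1+|A|^2)^{(p-2)/4}A$.

\begin{theorem}\label{thm:upper}
Let $1<p<\infty$ and $F\in C^2(\R^{N\times n})$. Assume that $F-\ell E_p$ is quasiconvex and $|F''(A)|\le L(1+|A|^2)^{(p-2)/2}$, where $\ell,L>0$. Then there is $\alpha=\alpha(n,N,p,L/\ell)>0$ such that every minimizer satisfies
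\[
V(\nabla u)\in W^{s,2}_{\mathrm{loc}}(\Omega;\R^{N\times n})\quad\text{for }0<s<\alpha/2,\qquad \dim\Sigma(u)\le n-\alpha.
\]
\end{theorem}

Section \ref{sec:examples} contains two further examples. For linear growth the singular set can have dimension $n$ (Theorem \ref{thm:full}). An $n$-dimensional current minimizing a smooth elliptic parametric integrand can have a singular set of any dimension $d<n$ (Theorem \ref{thm:param}).

Building an integrand around the gradient image of a chosen map is the strategy of \cite{SY,MoS,Be}, and the use of minors to prove rigidity follows \cite{Ba,Sv}. Our $N$ is large and $F$ is not analytic. We do not know whether singular minimizers exist for $n=N=2$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Throughout, $n\ge2$ and $\Omega\subset\R^n$ is a bounded Lipschitz domain. Matrices carry the Euclidean norm, $I$ is the identity matrix, $|S|$ is the Lebesgue measure of a set $S$, and $(f)_S$ is the mean of $f$ over $S$. By $\dim$ we mean Hausdorff dimension. A \emph{cutoff} is a smooth compactly supported function with values in $[0,1]$. The positive constants $c,C$ may change from line to line. For $\BV$ functions we use the notation of \cite{AFP}.

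\subsection{Quasiconvex integrands}

For $F\in C^1(\R^{N\times n})$ we write
\[
R_F(A,H):=F(A+H)-F(A)-F'(A)H.
\]
The function $F$ is \emph{quasiconvex} if $\int_{\R^n}R_F(A,\nabla\phi)\,dx\ge0$ for every $A$ and every $\phi\in C_c^\infty(\R^n;\R^N)$. The linear term contributes nothing to this integral. We call $F$ \emph{strongly quasiconvex} if $F-\ell E_p$ is quasiconvex for some $\ell>0$. Since $E_p''$ is positive definite for $p\ge1$,
\begin{equation}\label{eq:RE}
R_{E_p}(A,H)\ge c\min\{|H|,|H|^2\}\quad\text{for $A$ in a bounded set.}
\end{equation}

Let $\mathcal N$ be the space of quadratic forms on $\R^{N\times n}$ spanned by the $2\times2$ minors. If $q\in\mathcal N$, then $\int q(\nabla\phi)\,dx=0$ for all compactly supported Lipschitz maps $\phi$.

We need the standard Lipschitz truncation \cite{AF1,Zh}. It is obtained by extending $\phi$ from the set where the maximal function of $|\nabla\phi|$ is at most $2\lambda$.

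\begin{lemma}\label{lem:trunc}
There is $c_0=c_0(n,N)\ge1$ such that for $\phi\in C_c^\infty(\R^n;\R^N)$ and $\lambda>0$ one can find a compactly supported Lipschitz map $\tilde\phi$ with
\[
|\nabla\tilde\phi|\le c_0\lambda,\qquad
|\{\nabla\tilde\phi\ne\nabla\phi\}|\le\frac{c_0}{\lambda}\int_{\{|\nabla\phi|>\lambda\}}|\nabla\phi|\,dx.
\]
\end{lemma}

\subsection{Minimizers}

A map $u$ in $W^{1,p}(\Omega;\R^N)$, or in $\BV(\Omega;\R^N)$ if $p=1$, is a \emph{minimizer} if $\mathcal F(u)\le\mathcal F(v)$ for all $v$ in the same space with the same trace. All our integrands of linear growth have recession function $F^\infty=|\cdot|$, so the last term of \eqref{eq:functional} is $|D^su|(\Omega)$. The \emph{singular set} $\Sigma(u)$ is the complement in $\Omega$ of the largest open set on which $u$ is $C^1$.

The following form of partial regularity is proved in \cite{Ev,AF2} for $p\ge2$ and in \cite{CFM,DGK} for $1<p<2$. We use it only for Theorem \ref{thm:upper}.

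\begin{theorem}\label{thm:evans}
Let $F$ be as in Theorem \ref{thm:upper} and let $u$ be a minimizer. If $(|\nabla u-A|^p)_{B(x,r)}\to0$ as $r\to0$ for some matrix $A$, then $x\notin\Sigma(u)$.
\end{theorem}

\section{The differential inclusion}

\begin{definition}
A nonempty compact set $K\subset\R^{N\times n}$ is \emph{rigid} if it has the following properties.
\begin{itemize}
\item[(R1)] There is a smooth function $G\ge0$ on $\R^{N\times n}$, vanishing on $K$, such that for each $A\in K$ some $q_A\in\mathcal N$ is positive at all nonzero elements of $(K-A)\cup\ker G''(A)$.
\item[(R2)] If $\nu$ is a probability measure on $K$ with barycenter $\bar A$, and $\int q\,d\nu=q(\bar A)$ for all $q\in\mathcal N$, then $\nu$ is a Dirac mass.
\end{itemize}
\end{definition}

It is essential that $q_A$ may depend on $A$. A single $q\in\mathcal N$ with $q(B-A)\ge c|B-A|^2$ on $K\times K$ would make all solutions of $\nabla u\in K$ belong to $W^{2,2}_{\mathrm{loc}}$, by difference quotients.

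Nonempty compact subsets of rigid sets are rigid. So are products $K\times K'\subset\R^{(N+N')\times n}$: for (R1) add the functions and the forms, and for (R2) consider the marginals.

\subsection{Integrands with a given minimum set}

\begin{proposition}\label{prop:poly}
Let $K$ be rigid. There are $\eps,C>0$ and a smooth function $F_0\ge0$ with $F_0^{-1}(0)=K$ such that for every $A\in\R^{N\times n}$ some $q\in\mathcal N$ of norm at most $C$ satisfies
\begin{equation}\label{eq:poly}
R_{F_0}(A,H)\ge\eps|H|^2+q(H)\qquad\text{for all }H.
\end{equation}
\end{proposition}

\begin{proof}
Multiply $G$ by a cutoff equal to $1$ near $K$, and add a smooth nonnegative function that vanishes exactly on $K$ and equals $|A|^2$ for large $|A|$. This can only decrease $\ker G''(A)$ for $A\in K$. We may therefore assume that $G^{-1}(0)=K$ and that $G(A)=|A|^2$ for large $|A|$.

Fix $A\in K$. The form $G''(A)$ is nonnegative and $q_A$ is positive definite on its kernel, so $\frac{\Lambda}{2}G''(A)+q_A$ is positive definite for large $\Lambda$. Hence there are $c,r>0$ such that
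\begin{equation}\label{eq:support}
\Lambda G(A+H)+q_A(H)\ge c|H|^2
\end{equation}
for $|H|<r$ and all large $\Lambda$. Within $\{|H|\ge r\}$ we have $q_A(H)\ge c|H|^2$ on a neighborhood of $K-A$, and $G(A+H)\ge c|H|^2$ outside that neighborhood. Thus \eqref{eq:support} holds for all $H$ if $\Lambda$ is large enough.

Now $G(A+H)=R_G(A,H)$. Since $G'''$ is bounded,
\[
|R_G(A',H)-R_G(A,H)|\le C|A'-A||H|^2.
\]
By compactness, $G$ satisfies \eqref{eq:poly} at all points of an open set $\mathcal U\supset K$, with one $\eps$ and finitely many forms $q$.

Next let $A\notin K$, and let $M(B)$ be the vector of $2\times2$ minors of $B$. By (R2), the point $(A,M(A))$ is not in the convex hull of $\{(B,M(B)):B\in K\}$. Separation gives a polynomial
\[
P=\text{(affine function)}+q+\delta|\cdot|^2,\qquad q\in\mathcal N,\ \delta>0,
\]
with $P<0$ on $K$ and $P(A)>1$. A polynomial $|\cdot|^2-\rho^2$ serves for all large $A$. So there are finitely many such $P_j$ with $\max_jP_j\ge1$ outside $\mathcal U$.

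Take a smooth convex $\theta$ with $\theta=0$ on $(-\infty,0]$ and $\theta'=1$ on $[1,\infty)$. Convexity gives
\[
R_{\theta\circ P_j}(A,H)\ge\theta'(P_j(A))\bigl(\delta_j|H|^2+q_j(H)\bigr).
\]
Put $F_0:=G+\Lambda\sum_j\theta\circ P_j$. Then \eqref{eq:poly} holds in $\mathcal U$ for every $\Lambda>0$. Since $R_G(A,H)\ge-C|H|^2$, it holds outside $\mathcal U$ for large $\Lambda$.
\end{proof}

Inequality \eqref{eq:poly} says that $F_0-\eps|\cdot|^2$ is polyconvex. We now adjust the growth.

\begin{proposition}\label{prop:growth}
Let $K$ be rigid and $1\le p<\infty$. There is a smooth $F\ge E_p$, equal to $E_p$ outside a compact set, such that $F$ attains its minimum exactly on $K$ and $F-\ell E_p$ is quasiconvex for some $\ell>0$.
\end{proposition}

\begin{proof}
Write $E=E_p$ and let $K\subset B(0,\rho)$. Choose a smooth convex nondecreasing $\theta$ such that $\Psi:=\theta\circ E$ is constant for $|A|\le\rho$, strictly larger for $|A|>\rho$, and equal to $E$ for $|A|\ge2\rho$. Then $\Psi$ is convex and $\Psi\ge E$. Let $f$ be $F_0$ times a cutoff equal to $1$ on $B(0,8c_0\rho)$, and set
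\[
F:=\Psi+\kappa f.
\]
Only the quasiconvexity of $F-\ell E$, for small $\kappa,\ell>0$, needs proof.

Suppose that $|A|\ge2\rho$. Then $R_\Psi(A,\cdot)\ge R_E(A,\cdot)$. If $A\notin\spt f$, then $R_f(A,\cdot)\ge0$. If $A\in\spt f$, then $|R_f(A,\cdot)|\le CR_E(A,\cdot)$ by \eqref{eq:RE}. Thus $R_F(A,\cdot)\ge\frac12R_E(A,\cdot)$ for small $\kappa$.

Suppose that $|A|\le2\rho$. Then $R_\Psi(A,H)\ge c|H|^p$ for $|H|\ge5\rho$. For bounded $H$ this follows from the strict convexity of $\Psi$ near $A+H$. For large $H$ it follows from the growth of $\Psi$, where for $p=1$ we use $\max_{|A|\le2\rho}|\Psi'(A)|<1$. Given $\phi\in C_c^\infty$, put
\[
I_1:=\int_{\{|\nabla\phi|\le5\rho\}}|\nabla\phi|^2dx,\qquad
I_2:=\int_{\{|\nabla\phi|>5\rho\}}|\nabla\phi|^pdx.
\]
Apply Lemma \ref{lem:trunc} with $\lambda=5\rho$. Then $|\{\nabla\tilde\phi\ne\nabla\phi\}|\le CI_2$, and $f=F_0$ on the range of $A+\nabla\tilde\phi$. Since $f$ is bounded, \eqref{eq:poly} gives
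\[
\int R_f(A,\nabla\phi)\,dx\ge\int R_{F_0}(A,\nabla\tilde\phi)\,dx-CI_2\ge\eps I_1-CI_2.
\]
Hence $\int R_F(A,\nabla\phi)\,dx\ge\kappa\eps I_1+(c-C\kappa)I_2$. As $\int R_E(A,\nabla\phi)\,dx\le C(I_1+I_2)$, it remains to choose first $\kappa$ and then $\ell$ small.
\end{proof}

\subsection{Construction of the map}\label{sec:map}

\subsubsection{The Cantor set}

Let $\Omega=(-1,1)^n$ and $0<\lambda<1/2$. Let $S_i(x)=\lambda x+b_i$, $i=1,\dots,m$, with distinct points $b_i\in\{-\frac12,\frac12\}^n$. Choose $Q=(1+\delta)\Omega$ with $\delta>0$ and $\lambda(1+\delta)<1/2$. The cubes $S_i\overline Q$ are disjoint and lie in $\Omega$.

For a word $w=i_1\dots i_k$ of length $|w|=k\ge0$, put $S_w=S_{i_1}\circ\dots\circ S_{i_k}$. The compact set
\[
\Sigma:=\bigcap_{k}\bigcup_{|w|=k}S_w\overline Q\subset\Omega
\]
has dimension $\log m/\log(1/\lambda)<n$. Every value in $[0,n)$ is obtained with $m=1$ or $m=2^n$.

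The open set $U:=Q\setminus\bigcup_iS_i\overline\Omega$ is connected, since $n\ge2$. Call $wi$ a \emph{child} of $w$. For $w\ne w'$,
\begin{equation}\label{eq:overlap}
S_wU\cap S_{w'}U=\emptyset\quad\text{unless one word is a child of the other.}
\end{equation}
Indeed, $S_wQ$ and $S_{w'}Q$ are disjoint if neither word extends the other, and $S_{w'}U\subset S_{wi}\Omega$ if $w'$ begins with $wij$.

Take $\zeta\in C_c^\infty(Q)$ with $\zeta=1$ near $\overline\Omega$ and $\int\zeta\,dx=0$. The function $\zeta-\sum_i\zeta\circ S_i^{-1}$ belongs to $C_c^\infty(U)$ and has integral zero. As $U$ is connected, it equals $\Div X$ for some $X\in C_c^\infty(U;\R^n)$. The following sum telescopes:
\begin{equation}\label{eq:div}
\sum_w(\Div X)(S_w^{-1}x)=\zeta(x)=1\qquad\text{for }x\in\Omega\setminus\Sigma.
\end{equation}

\subsubsection{The building block}

Fix $r>0$ with $4r<\dist(\spt X,\R^n\setminus U)$, and let $\mathcal Z$ be a maximal $r$-separated subset of $\spt X$. Each closed ball of radius $6r$ contains at most $k:=13^n$ of its points. So $\mathcal Z$ splits into classes $\mathcal Z_1,\dots,\mathcal Z_k$ such that the balls $\overline B(z,3r)$ within a class are disjoint. By a partition of unity,
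\[
X=\sum_{j=1}^kX_j,\qquad\spt X_j\subset\bigcup_{z\in\mathcal Z_j}B(z,r).
\]

Let $\vartheta$ be smooth and nonincreasing, with $\vartheta=1$ on $[0,2r]$ and $\vartheta=0$ on $[3r,\infty)$. Set
\[
Y_j(y):=\sum_{z\in\mathcal Z_j}\vartheta(|y-z|)(y-z).
\]
Then $\nabla Y_j=I$ near $\spt X_j$. For a unit vector $\eta$ and $y\in B(z,3r)$, $z\in\mathcal Z_j$, we have
\[
\eta\cdot\nabla Y_j(y)\eta=\vartheta(|y-z|)+\vartheta'(|y-z|)\frac{(\eta\cdot(y-z))^2}{|y-z|}.
\]
Consequently
\begin{equation}\label{eq:monotone}
\eta\cdot(I-\nabla Y_j)\eta\ge0\quad\text{on }\R^n.
\end{equation}

Put $W:=\bigcup_{z\in\mathcal Z}B(z,4r)$, and let $\chi$ be a cutoff supported in $U$ with $\chi=1$ on $W$. With $Z(y):=y\otimes y\in\R^{n^2}$, define for $(y,t)\in\R^n\times\R$
\[
\Phi(y,t):=\Bigl(\chi(y)y,\ t\chi(y)y,\ \chi(y)Z(y),\ \bigl(X_j(y),Y_j(y)\bigr)_{j=1}^k\Bigr)\in\R^{N_0}.
\]
The number $N_0=2n+n^2+2nk$ depends only on $n$. We write $\nabla\Phi$ for the gradient in $y$.

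For $y\in W$, the second and third blocks of $\nabla\Phi(y,t)$ form the matrix
\[
J(y,t):=(tI,\nabla Z(y)),
\]
which is linear in $(y,t)$. For $i\ne l$, the minor of $\nabla(y_i^2,y_iy_l)$ in the columns $i,l$ is $2y_i^2$. A principal $2\times2$ minor of $tI$ is $t^2$. Hence there is a linear combination $q^*$ of $2\times2$ minors with
\begin{equation}\label{eq:qstar}
q^*(J(y,t))=|y|^2+t^2.
\end{equation}
In particular $J$ is injective.

\subsubsection{The map}

We give each word a real label from which the labels of its parent and its children can be recovered smoothly. This is the coding of the past familiar from solenoids in dynamics. With $\sigma:=1/(2m+2)$, let
\[
t_\emptyset:=0,\qquad t_{wi}:=i+\sigma t_w.
\]
Then $t_w\in[0,m+1]$ and $t_{wi}\in[i,i+\frac12]$. Define $u=(u^0,u^1)\colon\R^n\to\R^{2N_0}$ by
\begin{equation}\label{eq:u}
u^e(x):=\sum_{|w|\equiv e\ (\mathrm{mod}\ 2)}\lambda^{|w|}\,\Phi(S_w^{-1}x,t_w),\qquad e=0,1.
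\end{equation}

By \eqref{eq:overlap}, the terms of each sum have disjoint supports. Their gradients are uniformly bounded, and the sums converge uniformly and are locally finite outside $\Sigma$. Thus $u$ is Lipschitz, compactly supported in $Q$, and smooth outside $\Sigma$. Every neighborhood of a point of $\Sigma$ contains some $S_wU$, and on that set the first block of $\nabla u^e$, $e\equiv|w|$, takes both values $0$ and $I$. Therefore $\Sigma(u)=\Sigma$.

Let $\gamma$ be a cutoff supported in $(-\frac14,\frac34)$ and equal to $1$ on $[0,\frac12]$. Write matrices as $A=(A^0,A^1)$. Define smooth maps $\Gamma_e\colon\R^n\times\R\to\R^{2N_0\times n}$ by
\begin{align*}
\Gamma_e(y,t)^e&:=\nabla\Phi(y,t),\\
\Gamma_e(y,t)^{1-e}&:=\sum_{i=1}^m\Bigl[\nabla\Phi(S_i^{-1}y,\,i+\sigma t)+\gamma(t-i)\,\nabla\Phi\Bigl(S_iy,\frac{t-i}{\sigma}\Bigr)\Bigr].
\end{align*}
For $t=t_w$, the first terms in the sum come from the children of $w$. The factor $\gamma(t_w-i)$ is $1$ if $w$ ends in $i$ and $0$ otherwise, so the remaining terms give the contribution of the parent. By \eqref{eq:overlap},
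\begin{equation}\label{eq:chart}
\nabla u(S_wy)=\Gamma_e(y,t_w)\qquad\text{for }y\in U,\ |w|\equiv e.
\end{equation}

\subsection{Rigidity of the gradient image}

Let $K$ be the closure of $\nabla u(\Omega\setminus\Sigma)$, and put $K_e:=K\cap\Gamma_e(W\times\R)$. Denote by $P_{ej}(A)$ and $T_{ej}(A)$ the $n\times n$ blocks of $A^e$ that correspond to $X_j$ and $Y_j$.

\begin{lemma}\label{lem:facts}
The following hold.
\begin{itemize}
\item[(i)] $\sum_{e,j}\tr P_{ej}(A)=1$ for all $A\in K$.
\item[(ii)] If $A\in K$ and $P_{ej}(A)\ne0$, then $A=\Gamma_e(y,t)$ with $y\in W$ and $\nabla Y_j=I$ near $y$. In particular $T_{ej}(A)=I$.
\item[(iii)] For a unit vector $\eta$, the function $A\mapsto\eta\cdot(I-T_{ej}(A))\eta$ is nonnegative on $K$ and equals $1$ on $K\setminus K_e$.
\item[(iv)] $K\setminus K_e$ is compact.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is \eqref{eq:div}. For each $e$, \eqref{eq:chart} and passage to the closure give
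\[
K\subset\{A:A^e=0\}\cup\Gamma_e(\spt\chi\times[0,m+1]).
\]
Since $X_j$ and $Y_j$ are supported in $W$, this and \eqref{eq:monotone} prove (ii) and (iii).

For (iv), suppose that $\nabla\Phi(y,t)=\nabla\Phi(y_0,t_0)$ with $y_0\in W$. The first block gives $\chi(y)I+y\otimes\nabla\chi(y)=I$. As $n\ge2$, this forces $\chi(y)=1$, and then $\nabla\chi(y)=0$ because $\chi\le1$. The next two blocks give $J(y,t)=J(y_0,t_0)$, so $y=y_0$. Also $A^e\ne0$ on $K_e$. Hence $K\setminus K_e$ is the intersection of $K$ with the closed set
\[
\{A:A^e=0\}\cup\Gamma_e\bigl((\spt\chi\setminus W)\times[0,m+1]\bigr).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:rigid}
The set $K$ is rigid.
\end{proposition}

\begin{proof}
Apply a linear left inverse of $J$ to the second and third blocks of $A^e$, and call the result $\pi_eA\in\R^{n+1}$. Apply $q^*$ to the same blocks, and call the result $q_e(A)$. Then $A=\Gamma_e(\pi_eA)$ on $K_e$. By \eqref{eq:qstar},
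\begin{equation}\label{eq:qe}
q_e(H)=|\pi_eH|^2\quad\text{for $H$ in the linear span of }\Gamma_e(W\times\R).
\end{equation}

We begin with an identity used for both (R1) and (R2). Let $A$ lie in the convex hull of $K$. By Lemma \ref{lem:facts}(i), there are $e,j$ with $P_{ej}(A)\ne0$. Write $P=P_{ej}$ and $T=T_{ej}$. Since $n\ge2$, we can choose $a,b\in\R^n$ and a unit vector $\eta$ with
\[
a\cdot P(A)b=1,\qquad a\cdot P(A)\eta=0.
\]
For $n\times n$ matrices $M_1,M_2$ put
\[
\mathcal B(M_1,M_2):=(a\cdot M_1b)(\eta\cdot M_2\eta)-(a\cdot M_1\eta)(\eta\cdot M_2b).
\]
The form $q(H):=\mathcal B(P(H),T(H))$ belongs to $\mathcal N$. Our choices and Lemma \ref{lem:facts}(ii) give
\begin{equation}\label{eq:key}
\mathcal B(P(A),M_2)=\eta\cdot M_2\eta,\qquad
\mathcal B(P(B),T(B)-I)=0\quad\text{for }B\in K.
\end{equation}

To prove (R2), let $A$ be the barycenter of $\nu$. The function $B\mapsto\mathcal B(P(B),T(B)-I)$ is the sum of $q$ and a linear function, so it commutes with $\nu$. By \eqref{eq:key} and Lemma \ref{lem:facts}(iii),
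\[
0=-\mathcal B(P(A),T(A)-I)=\int\eta\cdot(I-T(B))\eta\,d\nu(B)\ge\nu(K\setminus K_e).
\]
Thus $\nu$ is carried by $K_e$. By \eqref{eq:qe}, the identity $\int q_e\,d\nu=q_e(A)$ says that $\pi_e$ has variance zero. Since $\pi_e$ is injective on $K_e$, the measure $\nu$ is a Dirac mass.

To prove (R1), use Lemma \ref{lem:facts}(iv) to choose smooth functions $\beta_e\ge0$ vanishing exactly on $K\setminus K_e$. The function
\[
G(B):=\sum_{e=0,1}\beta_e(B)\,|B-\Gamma_e(\pi_eB)|^2
\]
vanishes on $K$. Fix $A\in K$ and make the choices above. Then $A\in K_e$ and $T(A)=I$. For $B\in K$, \eqref{eq:key} gives
\[
q(B-A)=\mathcal B(P(B)-P(A),T(B)-I)=\eta\cdot(I-T(B))\eta.
\]
This is nonnegative, and equals $1$ if $B\notin K_e$. For $B\in K_e\setminus\{A\}$ we have $q_e(B-A)>0$ by \eqref{eq:qe}. Hence $q_A:=\Lambda q+q_e$ is positive on $(K-A)\setminus\{0\}$ for large $\Lambda$.

Finally, let $0\ne H\in\ker G''(A)$. Since $\beta_e(A)>0$, we have $H=\Gamma_e'(\pi_eA)\pi_eH$. Thus $\pi_eH\ne0$, and $T(H)=0$ by Lemma \ref{lem:facts}(ii). It follows that $q(H)=0$ and $q_A(H)=|\pi_eH|^2>0$.
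\end{proof}

\section{The size of the singular set}

\subsection{Estimate from below}\label{sec:below}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the map $u$ of \eqref{eq:u} with $\dim\Sigma=d$. To obtain uniqueness we append the map $Z$. Let $\tilde u:=(u,Z)$, so that $N=2N_0+n^2$ and $\Sigma(\tilde u)=\Sigma$. Let $\tilde K$ be the closure of $\nabla\tilde u(\Omega\setminus\Sigma)$.

By \eqref{eq:qstar}, some combination $q_Z$ of $2\times2$ minors satisfies $q_Z(\nabla Z(y))=|y|^2$. Hence $\nabla Z(\overline\Omega)$ is rigid, with $G$ the squared distance to the subspace $\nabla Z(\R^n)$. So $\tilde K\subset K\times\nabla Z(\overline\Omega)$ is rigid by Proposition \ref{prop:rigid}. Let $F$ be the integrand given for $\tilde K$ by Proposition \ref{prop:growth}. Since $|\Sigma|=0$,
\[
\mathcal F(\tilde u)=|\Omega|\min F,
\]
and $\tilde u$ is a minimizer.

Let $(v,z)$ be another minimizer with the same trace. Its derivative has no singular part and lies in $\tilde K$ almost everywhere. In particular $(v,z)$ is Lipschitz and $\nabla z(x)=\nabla Z(y(x))$ for some $y(x)$. Then
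\[
0=\int_\Omega q_Z(\nabla z-\nabla Z)\,dx=\int_\Omega|y(x)-x|^2dx.
\]
For $x\in\Omega\setminus\Sigma$, the continuity of $\nabla u$ at $x$ shows that $\nabla\tilde u(x)$ is the only element of $\tilde K$ with last block $\nabla Z(x)$. Therefore $(v,z)=\tilde u$.
\end{proof}

\subsection{Estimate from above}

As in \cite{KM}, we combine Caccioppoli's inequality with a quantity that is summable over scales. We use the defect in Jensen's inequality for $E=E_p$. It telescopes exactly and requires no bound on $\nabla u$.

In this subsection $F$ is as in Theorem \ref{thm:upper} and $u$ is a minimizer. The constants $c,C$ depend only on $n,N,p,L/\ell$. For a matrix $A$, put
\[
\varphi_A(t):=\int_0^t(1+|A|+s)^{p-2}s\,ds.
\]
This function is convex, and $\varphi_A(\tau t)\le\tau^{\max\{2,p\}}\varphi_A(t)$ for $\tau\ge1$. We use the standard equivalences
\begin{equation}\label{eq:equiv}
R_E(A,H)\approx\varphi_A(|H|)\approx|V(A+H)-V(A)|^2,
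\end{equation}
whose constants are independent of $A$ and $H$; see \cite{DE}. The bound on $F''$ gives $|R_F|\le CLR_E$.

The first lemma is the inequality of Evans \cite{Ev}. We recall the proof to show that the constant does not depend on $A$.

\begin{lemma}\label{lem:cacc}
Let $Q\subset\Omega$ be a cube of side $r$, and let $v(x)=u(x)-Ax-b$. Then
\[
\int_{\frac12Q}\varphi_A(|\nabla v|)\,dx\le C\int_Q\varphi_A(|v|/r)\,dx.
\]
\end{lemma}

\begin{proof}
Let $Q_s\subset Q_t$ be the cubes concentric with $Q$ with sides $r/2\le s<t\le r$. Let $\eta$ be a cutoff supported in $Q_t$, equal to $1$ on $Q_s$, with $|\nabla\eta|\le C/(t-s)$. Write $\bar F=R_F(A,\cdot)$. Strong quasiconvexity and minimality give
\begin{align*}
\ell\int_{Q_s}R_E(A,\nabla v)\,dx&\le\int_{Q_t}\bar F(\nabla(\eta v))\,dx\\
&\le\int_{Q_t}\bigl[\bar F(\nabla(\eta v))-\bar F(\nabla v)+\bar F(\nabla(v-\eta v))\bigr]dx.
\end{align*}
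The last integrand vanishes on $Q_s$. Hence
\[
\int_{Q_s}\varphi_A(|\nabla v|)\,dx\le C\int_{Q_t\setminus Q_s}\varphi_A(|\nabla v|)\,dx+C\int_Q\varphi_A\Bigl(\frac{|v|}{t-s}\Bigr)dx.
\]
Hole filling and the iteration lemma \cite[Lemma 6.1]{Gi} finish the proof.
\end{proof}

\begin{lemma}\label{lem:interp}
For $0<\delta<1$ there is a multiple $m=m(n,\delta)$ of $4$ with the following property. Divide a cube $Q$ of side $r$ into $m^n$ congruent cubes $Q'$. For $v\in W^{1,p}(Q;\R^N)$ there is $b\in\R^N$ such that, for every $A$,
\[
\int_Q\varphi_A\Bigl(\frac{|v-b|}r\Bigr)dx\le C\sum_{Q'}|Q'|\,\varphi_A(|(\nabla v)_{Q'}|)+C\delta\int_Q\varphi_A(|\nabla v|)\,dx.
\]
\end{lemma}

\begin{proof}
We may take $Q=(0,1)^n$. Fix $\varrho\in C_c^\infty(Q)$ with integral $1$, and let $b=\int v\varrho\,dx$. Integration along segments gives Sobolev's formula
\[
v(x)-b=\int_Q\nabla v(y)k(x,y)\,dy,\qquad
k(x,y)=(x-y)\int_1^\infty\varrho(x+s(y-x))s^{n-1}ds.
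\]
The kernel is continuous on $\overline Q\times\overline Q$ off the diagonal, and $|k|\le C|x-y|^{1-n}$. Put
\[
\|k\|:=\sup_x\int_Q|k(x,y)|\,dy+\sup_y\int_Q|k(x,y)|\,dx.
\]
Cut $k$ off near the diagonal and use uniform continuity. For large $m$ we obtain $k=k_1+k_2$, where $k_1(x,\cdot)$ is constant on each $Q'$, $\|k_1\|\le C$ and $\|k_2\|\le\delta$. In the integral with $k_1$, we can replace $\nabla v$ by its means over the cubes $Q'$.

For any kernel with $\|k_i\|\le\beta$, Jensen's inequality gives
\[
\int_Q\varphi_A\Bigl(\frac1\beta\int_Q|k_i(x,y)||g(y)|\,dy\Bigr)dx\le\int_Q\varphi_A(|g|)\,dy.
\]
Apply this to both kernels, and use the doubling property of $\varphi_A$ together with $\varphi_A(\delta t)\le\delta\varphi_A(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
For a cube $Q\subset\Omega$ let $A=(\nabla u)_Q$ and
\[
D(Q):=\int_Q\bigl[E(\nabla u)-E(A)\bigr]dx=\int_QR_E(A,\nabla u-A)\,dx.
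\]
For a subcube $Q'$ we have
\[
\int_{Q'}R_E(A,\nabla u-A)\,dx=D(Q')+|Q'|\,R_E\bigl(A,(\nabla u)_{Q'}-A\bigr).
\]
The last term is nonnegative, and its sum over a subdivision of $Q$ is $D(Q)-\sum D(Q')$. Combine Lemmas \ref{lem:cacc} and \ref{lem:interp} with \eqref{eq:equiv}, and fix $\delta$ small. This gives
\begin{equation}\label{eq:scales}
\sum_{Q'\subset\frac12Q}D(Q')\le C_1\Bigl(D(Q)-\sum_{Q'}D(Q')\Bigr)+2^{-n-1}D(Q).
\end{equation}

We average over the position of $Q$. Let $Q(x,r)$ be the cube with center $x$ and side $r$. Fix a cutoff $\eta$ supported in $\Omega$, and for small $r$ define
\[
e(r):=r^{-n}\int\eta(x)D(Q(x,r))\,dx.
\]
Since $0\le D(Q)\le\int_QE(\nabla u)\,dx$, the function $e$ is bounded. For the same reason, translating $\eta$ by a vector of length at most $\sqrt n\,r$ changes $e(r/m)$ by $O(r)$. Here $O$ may depend on $u$ and $\eta$. Integrating \eqref{eq:scales} against $r^{-n}\eta(x)$ therefore yields
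\[
2^{-n}e(r/m)\le C_1\bigl(e(r)-e(r/m)\bigr)+2^{-n-1}e(r)+O(r).
\]
Choose $\alpha\in(0,1)$ with
\[
\frac{C_1+2^{-n-1}}{C_1+2^{-n}}\le m^{-\alpha}.
\]
Then $e(r/m)\le m^{-\alpha}e(r)+O(r)$, and iteration gives $e(r)=O(r^\alpha)$.

Write $f=V(\nabla u)$, and fix a ball $B$ with $\eta=1$ near $\overline B$. By \eqref{eq:equiv},
\[
\int_Q\int_Q|f(x)-f(y)|^2dx\,dy\le C|Q|D(Q).
\]
Averaging over $Q=Q(z,r)$ gives
\[
\int_B\int_{B\cap B(x,r/2)}|f(x)-f(y)|^2dy\,dx\le Cr^ne(r)=O(r^{n+\alpha}).
\]
Summing over dyadic $r$, we find for $0<\beta<\alpha$ that
\[
h(x):=\int_B\frac{|f(x)-f(y)|^2}{|x-y|^{n+\beta}}\,dy
\]
is integrable on $B$. This is the asserted fractional differentiability.

Let $0<\tau<\beta$. By the density theorem \cite[Theorem 2.56]{AFP}, we have $\int_{B(x,r)}h\,dy=O(r^{n-\tau})$ for $\mathcal H^{n-\tau}$-almost every $x\in B$. At such a point,
\[
\bigl(|f-(f)_{B(x,r)}|^2\bigr)_{B(x,r)}\le Cr^{\beta-n}\int_{B(x,r)}h\,dy=O(r^{\beta-\tau}).
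\]
The means $(f)_{B(x,r)}$ therefore converge. As $V$ is onto, their limit is $V(A)$ for some $A$, and $(|f-V(A)|^2)_{B(x,r)}\to0$. By \eqref{eq:equiv} and the inequality $t^p\le\eps+C_{\eps,A}\varphi_A(t)$, Theorem \ref{thm:evans} applies at $x$. Hence $\mathcal H^{n-\tau}(\Sigma(u))=0$ for every $0<\tau<\alpha$.
\end{proof}

\subsection{Two further examples}\label{sec:examples}

The partial regularity theorem for $\BV$ minimizers in \cite{GK} assumes smoothness, linear growth and strong quasiconvexity. Under these hypotheses no bound on $\dim\Sigma(u)$ below $n$ holds, even for a fixed integrand. In our example the pieces of the singular set accumulate at the boundary, and we make no claim about the growth of $F''$.

\begin{theorem}\label{thm:full}
Let $\Omega=\{1<|x|<2\}$ and $N=2N_0+1$. There is $F\in C^\infty(\R^{N\times n})$, with $|F-E_1|\le1$ and $F-\frac12E_1$ quasiconvex, such that $\mathcal F$ has a minimizer in $\BV(\Omega;\R^N)$ whose singular set has dimension $n$.
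\end{theorem}

\begin{proof}
Write $E=E_1$, and write matrices as $(a,B)$ with first row $a$. Let $v\in W^{1,1}(\Omega)$ be the radial function with $v'(r)=(r^{2n-2}-1)^{-1/2}$, whose graph is a catenoid. The field $\nabla v/E(\nabla v,0)=x/|x|^n$ is divergence free, so $v$ minimizes the area functional in $\BV(\Omega)$. The map $\nabla v$ is a diffeomorphism onto its image, and $|\nabla v(x)|\to\infty$ as $|x|\to1$.

Choose disjoint balls $D_j\Subset\Omega$, $j\ge1$, that converge to a point of the unit sphere. We shall find Lipschitz maps $w_j$, compactly supported in $D_j$, and functions $g_j\in C_c^\infty(\nabla v(D_j)\times\R^{2N_0\times n})$ such that:
\begin{itemize}
\item[(a)] $|\nabla w_j|\le1$, $|g_j|\le1$ and $\dim\Sigma(w_j)=n-1/j$;
\item[(b)] $(E+g_j)(a,B)\ge E(a,0)$, with equality at $(\nabla v(x),\nabla w_j(x))$ for almost every $x$;
\item[(c)] $g_j+2^{-j-1}E$ is quasiconvex.
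\end{itemize}
Then $F:=E+\sum_jg_j$ is a locally finite sum with the stated properties. By (b), the energy of any competitor is at least the area of its first component, with equality for $(v,\sum_jw_j)$. This map is therefore a minimizer, and (a) gives the dimension.

Fix $j$ and drop the index. Rescale \eqref{eq:u} to a map $\psi$ with compact support in $D$, such that $\dim\Sigma(\psi)=n-1/j$ and $\nabla\psi\in K$ almost everywhere in a neighborhood of $\Sigma(\psi)$. Let $\beta_1$ be a cutoff supported in that neighborhood and equal to $1$ near $\Sigma(\psi)$. Let $F_1$ be the integrand of Proposition \ref{prop:growth} for $K$ and $p=1$, minus its minimum. Put
\[
h(x,b):=\beta_1(x)F_1(b)+(1-\beta_1(x))\bigl(E(b-\nabla\psi(x))-1\bigr).
\]
This function is smooth and nonnegative, and $h(x,\nabla\psi(x))=0$ almost everywhere. Moreover $|\partial_b^ih|\le C(1+|b|)^{1-i}$ for $i=0,1,2$.

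Let $\gamma$ be a cutoff equal to $1$ on the unit ball and on the essential range of $\nabla\psi$. The functions
\[
k_\eps(x,b):=-\eps^{-2}\gamma(b)\bigl[E(\nabla v(x),\eps b)-E(\nabla v(x),0)\bigr],\qquad0<\eps\le1,
\]
are bounded in $C^2(\overline D\times\R^{2N_0\times n})$ and vanish for $b$ outside a fixed compact set. So we can fix $\Lambda$ such that $k_\eps(x,\cdot)+\Lambda F_1$ is quasiconvex and $k_\eps(x,\cdot)+\Lambda E(\cdot-b_0)$ is convex, for all $x,\eps$ and $|b_0|\le\|\nabla\psi\|_\infty$. Then $k_\eps(x,\cdot)+\Lambda h(x,\cdot)$ is quasiconvex.

Let $\beta_2$ be a cutoff supported in $D$ and equal to $1$ on $\spt\psi$. Set $w:=\eps\psi$ and
\[
g(\nabla v(x),\eps b):=\eps^2\beta_2(x)\bigl[k_\eps(x,b)+\Lambda\gamma(b/M)h(x,b)\bigr].
\]
Property (b) follows from the definitions.

Let $\delta>0$. The second derivatives in $b$ of $(1-\gamma(b/M))h$ are $O(1/M)$. So we can fix $M$ such that $g(a,\cdot)+\delta|\cdot|^2$ is quasiconvex for all $a$ and $\eps$. Now let $\eps\to0$. We have $g=O(\eps^2)$, and the second derivatives of $g$ that involve $a$ are $O(\eps)$. Hence
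\[
R_g\bigl((a,B),(a',B')\bigr)\ge R_{g(a,\cdot)}(B,B')-O(\eps)\bigl(|a'|^2+|B'|^2\bigr).
\]
For small $\eps$ it follows that $g+2\delta|\cdot|^2$ is quasiconvex, that (a) holds, and that $\spt g\subset\mathcal C:=\nabla v(\overline D)\times\overline B(0,1)$.

It remains to prove (c). If $\dist(A,\mathcal C)\le1$, Lemma \ref{lem:trunc} with $\lambda=1$ gives
\[
\int R_g(A,\nabla\phi)\,dx\ge-\bigl(C\delta+O(\eps^2)\bigr)\int\min\{|\nabla\phi|,|\nabla\phi|^2\}\,dx,
\]
with $C=C(n,N)$. If $\dist(A,\mathcal C)>1$, then $R_g(A,H)=g(A+H)=O(\eps^2)$, and this vanishes unless $A+H\in\mathcal C$. In that case $|H|>1$, and with $\hat H=H/|H|$,
\[
R_E(A,H)\ge\int_0^1\tau\,E''(A+H-\tau\hat H)[\hat H,\hat H]\,d\tau\ge c(\mathcal C)>0.
\]
In view of \eqref{eq:RE}, choosing first $\delta$ and then $\eps$ small proves (c).
\end{proof}

Our last example concerns parametric functionals $\int\Psi(\vec T)\,d\|T\|$ on $n$-dimensional integral currents $T$ in $\R^{n+N}$; see \cite{Al1} and \cite[Chapter 5]{Fe}. Singular sets of minimizers have dimension at most $n-2$ for the area integrand \cite{Al2} and for elliptic integrands in codimension one \cite{SSA}.

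Let $\mathcal G$ be the manifold of unit simple $n$-vectors. We require that there be $\eps>0$ such that for every $\omega\in\mathcal G$ some linear form $L_\omega$ satisfies
\begin{equation}\label{eq:elliptic}
\Psi(\omega)=L_\omega(\omega),\qquad\Psi(\xi)\ge L_\omega(\xi)+\eps|\xi-\omega|^2\quad\text{for all }\xi\in\mathcal G.
\end{equation}
Since $|\xi-\omega|^2=2-2\omega\cdot\xi$, integration over a current with the same boundary as a flat disk shows that \eqref{eq:elliptic} implies ellipticity in the sense of \cite[5.1.2]{Fe}.

\begin{theorem}\label{thm:param}
Let $0\le d<n$ and $N=2N_0$. There are a smooth, positive, even $\Psi$ satisfying \eqref{eq:elliptic} and a Lipschitz graph in $\R^{n+N}$ that minimizes $\int\Psi(\vec T)\,d\|T\|$ among integral currents with the same boundary and has a singular set of dimension $d$.
\end{theorem}

\begin{proof}
Take $u$ and $K$ from Section 3, and $F_0$ from Proposition \ref{prop:poly}. Split $n$-vectors as $\omega=(\omega_0,\omega')$, where $\omega_0$ is the coefficient of $e_1\wedge\dots\wedge e_n$. The coordinates of
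\[
\omega(A):=(e_1,Ae_1)\wedge\dots\wedge(e_n,Ae_n)
\]
are $1$ and, up to sign, the minors of $A$. Every $\omega\in\mathcal G$ with $\omega_0\ne0$ equals $\omega_0\,\omega(A_\omega)$ for a unique matrix $A_\omega$. Fix $\rho$ with $|\omega(A)'|\le\rho$ on $K$, and put $\mathcal G_s:=\{\omega\in\mathcal G:|\omega'|\le s\omega_0\}$.

Choose a smooth norm $h$ on $\R^2$, even in each variable, whose unit circle contains the segments $\{\pm1\}\times[-\rho,\rho]$ and has positive curvature elsewhere. Then $\Psi_1(\omega):=h(\omega_0,|\omega'|)$ is a smooth norm, and $\Psi_1(\omega)\ge\omega_0$ with equality on $\mathcal G_\rho$. Its unit sphere has positive principal curvatures outside two flat disks. By compactness, the nonnegative quantity $\Psi_1(\xi)-\Psi_1'(\omega)\xi$ is
\begin{itemize}
\item at least $c|\xi-\omega|^2$ if $\omega\in\mathcal G\setminus(\pm\mathcal G_{2\rho})$ and $\xi\in\mathcal G$;
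\item at least $c$ if $\omega\in\mathcal G_{2\rho}$ and $\xi\in\mathcal G\setminus\mathcal G_{3\rho}$.
\end{itemize}

Let $f$ be $F_0$ times a cutoff equal to $1$ on $B(0,4\rho)$. The function $\Psi_2(\omega):=|\omega_0|f(A_\omega)$, extended by zero, is smooth and even on $\mathcal G$. For $\omega\in\mathcal G_{2\rho}$, multiply \eqref{eq:poly}, with $A=A_\omega$ and $A+H=A_\xi$, by $\xi_0$. This gives a linear form $L$, bounded independently of $\omega$, such that
\[
\Psi_2(\omega)=L(\omega),\qquad\Psi_2(\xi)\ge L(\xi)+c|\xi-\omega|^2\quad\text{for }\xi\in\mathcal G_{3\rho}.
\]
The case $\omega\in-\mathcal G_{2\rho}$ is symmetric. For all other $\omega$, smoothness gives a linear form $L$ with $|\Psi_2(\xi)-L(\xi)|\le C|\xi-\omega|^2$. Hence $\Psi:=\Psi_1+\kappa\Psi_2$ satisfies \eqref{eq:elliptic} for small $\kappa>0$.

We have $\Psi(\omega)\ge\omega_0$ on $\mathcal G$, with equality on almost all tangent planes of the graph of $u$ over $(-1,1)^n$. The closed form $dx_1\wedge\dots\wedge dx_n$ therefore calibrates this graph. A Lipschitz graph is a $C^1$ submanifold exactly where the map is $C^1$, so its singular set is $\Sigma\times\{0\}$.
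\end{proof}

\end{document}
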